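\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Transversal regularity of Levi-flat manifolds\\ and of anti-de Sitter eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\F}{{\mathcal F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

A Levi-flat 3-manifold is a 3-manifold $M$ with a smooth foliation $\F$ by Riemann surfaces. A map defined on $M$ is CR if it is holomorphic along the leaves (see Section~\ref{prelim}; smooth always means $C^\infty$). The CR equation contains no transversal derivative, so locally it gives no transversal regularity.

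We show that on a closed manifold the holonomy can supply the missing ellipticity. Our first theorem concerns embeddings.

\begin{theorem}\label{analytic}
Let $(M,\F)$ be a closed Levi-flat 3-manifold without transverse invariant measure, embedded in a complex manifold $Z$ by a smooth CR map. Then $M$ is a real analytic hypersurface of a locally closed complex surface $S\subset Z$, and $\F$ extends to a nonsingular holomorphic foliation of $S$.
\end{theorem}

\begin{example}
It is a long-standing conjecture that $\CP^2$ contains no closed smooth Levi-flat hypersurface. By Theorem~\ref{analytic}, any such hypersurface is real analytic, and hence invariant under an algebraic foliation. The conjecture therefore follows from the conjectured absence of exceptional minimal sets for algebraic foliations of $\CP^2$ \cite{CLS} (see Section~\ref{examples}).
\end{example}

Real analytic and smooth Levi-flat hypersurfaces have been studied by different methods. In the analytic case the foliation extends to a neighborhood. Lins Neto \cite{LN} used this to exclude such hypersurfaces from $\CP^n$, $n\geq3$. Canales Gonz\'alez \cite{Can} used it to prove that, in a projective surface, the foliation is algebraic if it has no transverse invariant measure. In the smooth case, the nonexistence theorems of Siu \cite{Siu} and Brinkschulte \cite{Bri} rest on $L^2$ estimates and need ambient dimension at least three. To our knowledge, no extension theorem for the foliation was known for smooth hypersurfaces of surfaces.

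Ohsawa and Sibony \cite{OS} proved that a closed Levi-flat manifold with a positive CR line bundle has a projective CR embedding of class $C^r$ for every finite $r$ (see also \cite{HM}). This leaves the problem of deciding when one can take $r=\infty$. The closest earlier result is due to Adachi \cite{Ad}. He found flat circle bundles on which positive line bundles pulled back from the base give no smooth embedding. For 3-manifolds without invariant measure we obtain a complete answer.

\begin{theorem}\label{algebraic}
A closed connected Levi-flat 3-manifold without transverse invariant measure has a smooth CR embedding in a projective space if and only if it is CR diffeomorphic to a real analytic hypersurface of a smooth projective surface, invariant under an algebraic foliation.
\end{theorem}

The other problem we settle comes from spectral geometry. Let $\Gamma\backslash G/H$ be a pseudo-Riemannian locally homogeneous space of reductive type. Kassel and Kobayashi ask whether smooth functions are dense in each joint $L^2$-eigenspace of the invariant differential operators \cite[Chapter 1, Question (b)]{KKbook}. They prove this for large classes of standard quotients, and Mehdi and Olbrich \cite{MO} construct bases of smooth eigenfunctions on compact standard quotients of Type I. We show that the answer is negative, already for closed anti-de Sitter 3-manifolds.

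Let $L$ be the group of holomorphic automorphisms of the unit disc $\D$, with its bi-invariant Lorentz metric. We normalize its Laplacian $\Box$ so that it induces on $\D$ the Laplace--Beltrami operator of curvature $-1$. This operator generates the algebra of bi-invariant operators. Let $\Gamma$ be a closed surface group, $\rho_0:\Gamma\to L$ a discrete and faithful representation, and $\rho:\Gamma\to L$ another representation. Assume that there is a $(\rho_0,\rho)$-equivariant map $\D\to\D$ with hyperbolic Lipschitz constant $c<1$. Then the quotient $Y$ of $L$ by the action $x\mapsto\rho_0(\gamma)x\rho(\gamma)^{-1}$ is a closed anti-de Sitter manifold. Up to finite coverings, all closed anti-de Sitter 3-manifolds arise in this way (see \cite{GK} and \cite[Chapter 9]{KK}). We call $\rho$ non-elementary if $\rho(\Gamma)$ has no finite orbit in $\overline\D$.

For an integer $k\geq2$, let
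$$
{\mathcal E}_k=\{u\in L^2(Y):\Box u=k(k-1)u\}.
$$
By \cite[Theorem 1.1]{KK}, ${\mathcal E}_k\neq0$ for all large $k$.

\begin{theorem}\label{ads}
Assume that $\rho$ is non-elementary.
\begin{enumerate}
\item The space ${\mathcal E}_k\cap C^\infty(Y)$ is finite-dimensional for every $k\geq2$. For all large $k$, it is not dense in ${\mathcal E}_k$.
\item If the Euler number of $\rho$ is zero, then ${\mathcal E}_k\cap C^\infty(Y)=0$ for every $k\geq2$.
\end{enumerate}
\end{theorem}

The proof of Proposition~\ref{finite} uses Kordyukov's transversal pseudodifferential calculus \cite{Ko}. There, an operator which is smoothing along the leaves has a principal symbol on the holonomy groupoid of the conormal bundle. In order zero, this symbol determines the operator modulo compact ones. Kordyukov applies the calculus to operators with holonomy invariant symbols, as on Riemannian foliations.

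We apply it when the length of conormal vectors is far from invariant. A CR function is fixed by a leafwise smoothing operator, and the symbol of this operator on $H^s$ can be made exponentially small in $s$. So the CR equation becomes transversally elliptic in high Sobolev spaces. Theorem~\ref{ads}(1) uses this for one large $s$. Theorem~\ref{analytic} uses the same symbol estimate for all $s$ at once.

\medskip\par
Contents:
\medskip\par
1. Transversal ellipticity of the CR equation

\hskip 12pt 1.1. Preliminaries

\hskip 12pt 1.2. The transversal symbol

\hskip 12pt 1.3. Reproducing operators

2. Smooth CR embeddings

\hskip 12pt 2.1. Transversal derivatives

\hskip 12pt 2.2. Change of chart

\hskip 12pt 2.3. Convergence

3. Eigenfunctions on anti-de Sitter manifolds

\hskip 12pt 3.1. Discrete series

\hskip 12pt 3.2. The matrix of an eigenfunction

\hskip 12pt 3.3. Boundary values

4. Analyticity and nonexistence results

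\hskip 12pt 4.1. Proof of main theorems

\hskip 12pt 4.2. Geometric examples

\hskip 12pt 4.3. Concluding remarks

\section{Transversal ellipticity of the CR equation}

\subsection{Preliminaries}\label{prelim}

Let $(M,\F)$ be a closed Levi-flat 3-manifold. It has foliated charts $(z,t)\in\C\times{\mathbb R}$, with smooth transition maps $(z'(z,t),t'(t))$ which are holomorphic in $z$. A CR line bundle is a line bundle with smooth CR transition functions. Given a chart centered at a point and a small $\delta>0$, we write
$$
W\subset V\subset U
$$
for the compact boxes $\{|z|\leq r,\ |t|\leq r\}$ with $r=\delta,2\delta,3\delta$.

Given a metric on the normal bundle $N=TM/T\F$, put $\phi=\log|dt|$ in each chart. A change of chart adds a function of $t$ to $\phi$, so the leafwise differential of $\phi$ is globally defined.

\begin{definition}
The metric on $N$ is {\bf positive} if $\phi_{z\bar z}>0$ in every chart.
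\end{definition}

The next fact is known (cf.\ \cite{DK,Can}).

\begin{proposition}\label{positive}
The bundle $N$ has a positive metric if and only if $\F$ has no transverse invariant measure.
\end{proposition}

\begin{proof}
An invariant measure defines a closed positive current. This current annihilates the leafwise exact form $i\partial\bar\partial\phi$, so no metric is positive.

Suppose that there is no invariant measure. Let $\Delta_\F$ be the Laplacian of a conformal leafwise metric. A probability measure $\nu$ is called harmonic if $\int\Delta_\F\psi\,d\nu=0$ for all $\psi\in C^\infty(M)$. By the main theorem of Deroin and Kleptsyn \cite{DK}, every harmonic measure has a negative Lyapunov exponent, that is, $\int\Delta_\F\phi\,d\nu>0$.

If none of the functions $\Delta_\F(\phi+\psi)$ were everywhere positive, the Hahn--Banach theorem would separate them from the open cone of positive functions in $C(M)$. The separating functional, normalized, would be a harmonic measure with $\int\Delta_\F\phi\,d\nu\leq0$, a contradiction.
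\end{proof}

In the rest of Sections 1 and 2, we fix a positive metric on $N$.

\subsection{The transversal symbol}

Let $E$ be a Hermitian line bundle on $M$. A smooth compactly supported kernel $\kappa$ on the holonomy groupoid defines a tangential operator $R(\kappa)$ on sections of $E$, by integration along the leaves. We use the classes $\Psi^{m,-\infty}(M,\F,E)$ of operators which are smoothing along the leaves and pseudodifferential of order $m$ across them. Their principal symbols are functions of pairs $(\gamma,\eta)$, where $\gamma$ is in the groupoid and $\eta$ is a nonzero conormal vector at its target. We need three facts from \cite[Sections 1.2--1.4]{Ko}.
\begin{itemize}
\item[(K1)] The operator $R(\kappa)$ belongs to $\Psi^{0,-\infty}$ and has the symbol $\kappa(\gamma)$.
\item[(K2)] Let $A$ be a classical pseudodifferential operator of order $m$, and let $B\in\Psi^{m',-\infty}$. Then $AB$ and $BA$ belong to $\Psi^{m+m',-\infty}$. Their symbols are $\sigma_A(\eta)\sigma_B(\gamma,\eta)$ and $\sigma_B(\gamma,\eta)\sigma_A(dh_\gamma^*\eta)$, where $h_\gamma$ is the holonomy.
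\item[(K3)] Operators of class $\Psi^{-1,-\infty}$ map $L^2$ continuously to $H^1$, and so are compact in $L^2$.
\end{itemize}

\subsection{Reproducing operators}

\begin{lemma}\label{kernel}
Fix a foliated chart and a sufficiently small $\delta$. There are $\theta<1$ and a smooth function $\chi\geq0$ of integral one, supported in $\{|z|\leq\delta\}$, with the following property. For every integer $s\geq1$ there is a smooth kernel $\kappa_s$ such that, for $(z,t)\in V$ and every CR function $b$ on $U$,
\begin{gather}
b(z,t)=\int\kappa_s(z,z',t)\,b(z',t)\,dA(z'),\label{repro}\\
|\kappa_s(z,z',t)|\,e^{s(\phi(z,t)-\phi(z',t))}\leq\theta^s\chi(z'-z).\label{symbol}
\end{gather}
In particular, if $P_q$ is the plaque of $U$ through $q\in V$, then
\begin{equation}\label{max}
|b(q)|e^{s\phi(q)}\leq\theta^s\max_{P_q}|b|e^{s\phi}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=2\phi_z(z,t)(z'-z)+\phi_{zz}(z,t)(z'-z)^2$. For small $\delta$, the Taylor formula gives $c_0>0$ such that
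$$
\phi(z',t)-\phi(z,t)-{\rm Re}\,h\geq c_0|z'-z|^2,\qquad |z'-z|\leq\delta.
$$
Take $\chi$ radial and supported in $\delta/2\leq|z|\leq\delta$, and set $\kappa_s=\chi(z'-z)e^{sh}$. Then (\ref{repro}) is the mean value property, and (\ref{symbol}) holds with $\theta=e^{-c_0\delta^2/4}$.
\end{proof}

\begin{proposition}\label{finite}
The smooth CR sections of any CR line bundle $E$ on $M$ form a finite-dimensional space.
\end{proposition}

\begin{proof}
Cover $M$ by the interiors of finitely many boxes $W_i$, with $E$ CR trivial over $U_i$. Multiply the kernels of Lemma~\ref{kernel} by a partition of unity in $(z,t)$, and add them. This gives a tangential operator $R_s$ which fixes every smooth CR section.

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$, for a connection $\nabla$ on $E$ and a Riemannian metric which induces the given metric on $N$. By (K1) and (K2), $\Lambda^sR_s\Lambda^{-s}$ belongs to $\Psi^{0,-\infty}$. Since $|\tau\,dt|=|\tau|e^\phi$, its symbol is obtained by replacing each $\kappa_s$ by
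$$
\kappa_s(z,z',t)\,e^{s(\phi(z,t)-\phi(z',t))}.
$$
This expression does not depend on the covector, so it is the symbol of a tangential operator $\widetilde R_s$. By (K3), $\Lambda^sR_s\Lambda^{-s}-\widetilde R_s$ is compact.

By (\ref{symbol}) and the Schur test, $\|\widetilde R_s\|\leq C\theta^s$ with $C$ independent of $s$. Hence $1-R_s$ is Fredholm on $H^s(M,E)$ for large $s$, and its kernel is finite-dimensional.
\end{proof}

\section{Smooth CR embeddings}

\subsection{Transversal derivatives}\label{derivatives}

Suppose that $M$ is embedded in a complex manifold $Z$ by a smooth CR map. For $q\in M$, the space $H_q=T_qM+iT_qM$ is a complex plane containing the line $T_q\F$. Choose holomorphic coordinates
$$
(x,y,u)\in\C\times\C\times\C^{\dim Z-2},
$$
centered at $q$, such that $dx\neq0$ on $T_q\F$ and $(dx,dy)$ is injective on $H_q$.

If $t$ is a transversal coordinate vanishing at $q$, then $(x,t)$ is a foliated chart. In this chart $y$ and $u$ are CR functions, and $y_t\neq0$. The complex vector field $D=y_t^{-1}\partial_t$ preserves CR functions. For holomorphic $g$, it satisfies $D(g(x,y))=(\partial g/\partial y)(x,y)$. Put
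$$
b_j=\frac{D^ju}{j!},\qquad \mu=|y_t|e^\phi.
$$
The covector $dy-y_x\,dx$ restricts to $y_t\,dt$ on $TM$, so $\mu$ is its norm as a conormal vector.

Fix finitely many such charts for which Lemma~\ref{kernel} holds with a common $\theta$, and whose boxes $W_i$ cover $M$. Computing $b_j$ and $\mu$ on $U_i$ in the $i$-th chart, define
$$
\beta_j=\max_i\max_{V_i}|b_j|\mu^j,\qquad
\Theta_n(R)=R+\sum_{j=2}^n\beta_jR^{j-1}.
$$
Applying (\ref{max}) with $s=j$ to the vector-valued CR function $b_jy_t^j$, we get
\begin{equation}\label{gain}
\beta_j\leq\theta^j\max_i\max_{U_i}|b_j|\mu^j.
\end{equation}

\subsection{Change of chart}

We now estimate the right-hand side of (\ref{gain}) in terms of the numbers $\beta_j$. It is essential that the constants do not depend on the number of derivatives.

\begin{lemma}\label{change}
For every $\eps\in(0,1/3)$ there are $\eta,C>0$ with the following property. If $n\geq2$, $R>0$ and $\Theta_n(R)\leq\eta$, then on every $U_i$
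$$
|b_j|\mu^jR^{j-1}\leq C(1-3\eps)^{-j}\,\Theta_n(R),\qquad 2\leq j\leq n.
$$
\end{lemma}

\begin{proof}
Let $q\in U_i$, and choose $i'$ with $q\in W_{i'}$. Primes refer to the chart $i'$, and $\Phi$ is the holomorphic change from primed to unprimed coordinates. The sets $U_i\cap W_{i'}$ are compact. Hence $\Phi$ is defined and uniformly bounded on a ball of fixed radius about $q$. All constants below are independent of $q$, $n$ and $R$.

\medskip
{\em Step 1. An osculating surface.} Restrict $y'$ and $b'_j$ to the plaque through $q$, and regard them as holomorphic functions of $\xi=x'-x'(q)$. The map
$$
G(\xi,\omega)=\Big(x'(q)+\xi,\ y'(\xi)+\omega,\ \sum_{j=0}^nb'_j(\xi)\,\omega^j\Big)
$$
parametrizes a complex surface $S_n$ with tangent plane $H_q$ at $q$. Write it as a graph $u'=g'(x',y')$.

By construction, $(D')^j(u'-g'(x',y'))$ vanishes on the plaque for $j\leq n$. Hence the distance from a point $m\in M$ to $S_n$ is $O({\rm dist}(m,q)^{n+1})$. This property does not depend on coordinates. Near $q$, the surface $S_n$ is also a graph $u=g(x,y)$, so the function $u-g(x,y)$ on $M$ vanishes to order $n+1$ at $q$. Applying $D^j$, we obtain
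\begin{equation}\label{taylor}
b_j(q)=\frac1{j!}\frac{\partial^jg}{\partial y^j}(x(q),y(q)),\qquad j\leq n.
\end{equation}

\medskip
{\em Step 2. Rescaling.} Put
$$
F(\xi,\omega)=R^{-1}\big[\Phi(G(R\xi,R\mu'(q)\omega))-\Phi(G(0,0))\big]=F_1+F_2,
$$
where $F_1$ is the linear part. The map $F_1$ is an isomorphism onto $H_q$, and it does not depend on $n$ or $R$. Let $P$ be the projection to the first two coordinates. Then $(PF_1)^{-1}$ is uniformly bounded.

The covectors $dy-y_xdx$ and $dy'-y'_{x'}dx'$ both vanish on $T_q\F$. So they are proportional on $H_q$, with a ratio of modulus $\mu(q)/\mu'(q)$. The second one pulls back under $F_1$ to $\mu'(q)d\omega$. It follows that
$$
\zeta_w:=(PF_1)^{-1}(0,\mu(q)w)=(aw,e^{i\vartheta}w),\qquad |a|\leq A-1,
$$
with a real $\vartheta$ and a uniform constant $A$.

Consider the polydisc $\Pi=\{|\xi|\leq A,\ |\omega|\leq1-\eps\}$, and note that $R\leq\eta$. If $\eta$ is small, the disc of radius $AR$ about $q$ in its plaque lies in $V_{i'}$, and $\mu'\geq(1-\eps)\mu'(q)$ on this disc. Therefore, on $\Pi$,
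$$
\sum_{j=2}^n|b'_j(R\xi)|\,|R\mu'(q)\omega|^j\leq\sum_{j=2}^n\beta_jR^j\leq R\,\Theta_n(R).
$$
The other nonlinear terms of $G(R\xi,R\mu'(q)\omega)$ involve only $y'$, $b'_0$ and $b'_1$, and are $O(R^2)$. In particular, this map stays within $O(R)$ of $q$, and composition with $\Phi$ adds a further error $O(R^2)$. Thus $F$ is holomorphic on $\Pi$, and
\begin{equation}\label{error}
\sup_\Pi|F_2|\leq C\,\Theta_n(R).
\end{equation}

\medskip
{\em Step 3. The slice $x=x(q)$.} For $|w|\leq1-3\eps$, we solve $PF(\zeta)=(0,\mu(q)w)$, that is,
$$
\zeta=\zeta_w-(PF_1)^{-1}PF_2(\zeta).
$$
The polydisc of radius $2\eps$ about $\zeta_w$ lies in $\Pi$. By (\ref{error}) and the Cauchy estimates, the right-hand side is a contraction of the polydisc of radius $\eps$ about $\zeta_w$, if $\eta$ is small. Its fixed point $\zeta(w)$ is holomorphic in $w$, vanishes at $w=0$, and satisfies $|\zeta(w)-\zeta_w|\leq C\Theta_n(R)$.

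Let $f(w)$ be the $u$-component of $F(\zeta(w))$. On the disc $|w|\leq1-3\eps$, it differs from a linear function by at most $C\Theta_n(R)$. For small $w$,
$$
Rf(w)=g(x(q),y(q)+R\mu(q)w)-u(q).
$$
By (\ref{taylor}), the $j$-th Taylor coefficient of $f$ is $b_j(q)\mu(q)^jR^{j-1}$ for $2\leq j\leq n$. The Cauchy estimates now give the lemma.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{surface}
The manifold $M$ is contained in a locally closed complex surface $S\subset Z$.
\end{proposition}

\begin{proof}
Choose $\eps$ with $\theta_1=\theta/(1-3\eps)<1$. By (\ref{gain}) and Lemma~\ref{change}, the condition $\Theta_n(R)\leq\eta$ implies
$$
\beta_jR^{j-1}\leq C\theta_1^j\,\Theta_n(R),\qquad 2\leq j\leq n.
$$
Choose $J\geq2$ with $C\sum_{j>J}\theta_1^j\leq1/2$. Summing over $J<j\leq n$, we find that, for all $n\geq J$,
$$
\Theta_n(R)\leq\eta\quad\Longrightarrow\quad\Theta_n(R)\leq2\Theta_J(R).
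$$
Choose $R_0>0$ with $2\Theta_J(R_0)<\eta$. The continuous function $\Theta_n$ vanishes at $0$, and it cannot take the value $\eta$ on $[0,R_0]$. Hence $\Theta_n(R_0)<\eta$ for all $n$, and
\begin{equation}\label{geometric}
\beta_j\leq\eta R_0^{1-j},\qquad j\geq2.
\end{equation}

In any of our charts, the identity $Db_j=(j+1)b_{j+1}$ gives
\begin{multline*}
u(x,t)-\sum_{j=0}^nb_j(x,t_0)\big(y(x,t)-y(x,t_0)\big)^j\\
=(n+1)\int_{t_0}^tb_{n+1}(x,\tau)\big(y(x,t)-y(x,\tau)\big)^ny_t(x,\tau)\,d\tau.
\end{multline*}
By (\ref{geometric}), the right-hand side tends to zero in $V_i$ when $|t-t_0|$ is small. So, near each of its points, $M$ lies in the complex surface
$$
u=\sum_{j\geq0}b_j(x,t_0)\,(y-y(x,t_0))^j.
$$

A holomorphic function which vanishes on a real hypersurface vanishes near it. Hence two such surfaces have the same germ at every common point of $M$. After shrinking, finitely many of them glue to the required surface $S$.
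\end{proof}

\begin{corollary}\label{extension}
Suppose that $M$ is a hypersurface of a complex surface $S$, and that $Z\to S$ is a holomorphic fibre bundle. Then every smooth CR section over $M$ extends to a holomorphic section over a neighborhood of $M$.
\end{corollary}

\begin{proof}
By Proposition~\ref{surface}, the graph of the section lies in a complex surface in $Z$. The projection of this surface to $S$ is injective on the graph, and it is a local biholomorphism along the graph. So it is a biholomorphism near the graph.
\end{proof}

\section{Eigenfunctions on anti-de Sitter manifolds}

In this section, we associate with a smooth eigenfunction on $Y$ a smooth CR section over a Levi-flat manifold. Fix $k\geq2$ and put $\lambda=k(k-1)$. We identify functions on $Y$ with $\Gamma$-invariant functions on $L$.

\subsection{Discrete series}

For $g\in L$, let $|g|$ be the hyperbolic distance from $0$ to $g(0)$. Let $\HH$ be the Hilbert space of holomorphic functions on $\D$ with
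$$
\|v\|^2=\frac{2k-1}{\pi}\int_\D|v|^2(1-|z|^2)^{2k-2}dA<\infty.
$$
The group $L$ acts unitarily on $\HH$ by $\pi(g^{-1})v=(v\circ g)(g')^k$. This is a discrete series representation, and its matrix coefficients satisfy $\Box\psi=\lambda\psi$. An orthonormal basis is
$$
e_l=\binom{l+k-1}{2k-1}^{1/2}z^{l-k},\qquad l\geq k.
$$

For an integer $p$, put $\|v\|_p^2=\sum l^{2p}|\langle v,e_l\rangle|^2$. Let $\HH^\infty$ be the space on which all these norms are finite. The generators of the Lie algebra act by tridiagonal matrices with entries $O(l)$, and the generator of rotations acts by $-il$. So, for $p\geq0$, $\|\cdot\|_p$ is the Sobolev norm of order $p$ of the representation. Since $\|{\rm Ad}\,g\|=e^{|g|}$, this and duality give
\begin{equation}\label{sobolev}
\|\pi(g)v\|_p\leq C_p\,e^{|p|\,|g|}\|v\|_p,\qquad p\in{\mathbb Z}.
\end{equation}

We need two estimates for matrix coefficients. First, for bounded $v$ and $w$,
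\begin{equation}\label{coefficient}
|\langle\pi(g)w,v\rangle|\leq C\sup|v|\,\sup|w|\,(1+|g|)e^{-k|g|}.
\end{equation}
Indeed, with $z_0=g(0)$, we have $|(g^{-1})'(z)|=(1-|z_0|^2)/|1-\bar z_0z|^2$. Then (\ref{coefficient}) follows from $1-|z|^2\leq2|1-\bar z_0z|$ and $\int_\D|1-\bar z_0z|^{-2}dA\leq C(1+|g|)$.

Second, for each $g$ there is $A$ such that, for all $p$,
\begin{equation}\label{diagonal}
\langle\pi(g)e_m,e_l\rangle=O((l+m)^{-p})\quad\text{if } l\geq Am\text{ or }m\geq Al.
\end{equation}
Indeed, $\pi(g)e_m$ is bounded by $C^m$ on a fixed disc of radius larger than one. The Cauchy estimates give the first case, and the second follows on replacing $g$ by $g^{-1}$.

\subsection{The matrix of an eigenfunction}

For a bounded function $u$ on $Y$ and $v,w\in\HH^\infty$, put
$$
B(v,w)=\int_Lu(x)\langle\pi(x)w,v\rangle\,dx,\qquad B_{lm}=B(e_l,e_m).
$$
The radial density of the Haar measure is a multiple of $\sinh|x|$. By (\ref{coefficient}), the integral converges and
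\begin{equation}\label{polynomial}
|B_{lm}|\leq C(lm)^k.
\end{equation}
The invariance of $u$ gives
\begin{equation}\label{invariance}
B\big(\pi(\rho_0(\gamma))v,\pi(\rho(\gamma))w\big)=B(v,w),\qquad\gamma\in\Gamma.
\end{equation}

\begin{lemma}\label{cone}
Let $u\in{\mathcal E}_k\cap C^\infty(Y)$.
\begin{enumerate}
\item If the forms $B$ associated with $u$ and $\bar u$ both vanish, then $u=0$.
\item For all $A\geq1$ and $p$, we have $B_{lm}=O(m^{-p})$ when $A^{-1}\leq l/m\leq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_\alpha$ be the rotation by $\alpha$, and let $a_r$ be the translation of length $r$ along the real diameter. Write
$$
u(r_\alpha a_rr_\beta)=\sum_{l,m\in{\mathbb Z}}u_{lm}(r)e^{i(l\alpha+m\beta)}.
$$
The functions $u_{lm}$ are bounded by $\sup|u|$. In these coordinates, $\Box u=\lambda u$ reads
\begin{equation}\label{ode}
u_{lm}''+\coth r\,u_{lm}'+V_{lm}u_{lm}=\lambda u_{lm},\qquad
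V_{lm}=\frac{2lm\cosh r-l^2-m^2}{\sinh^2r}.
\end{equation}

(1) Put $\sigma=\tanh^2(r/2)$. The solutions of (\ref{ode}) which are bounded near $r=0$ are the multiples of
$$
\sigma^{|l-m|/2}(1-\sigma)^k\,{}_2F_1\big(k+\max(l,m),\,k-\min(l,m);\,1+|l-m|;\,\sigma\big).
$$
As $\sigma\to1$, this function is asymptotic to a nonzero multiple of $(1-\sigma)^{1-k}$, unless one of the first two parameters is a nonpositive integer. Hence $u_{lm}=0$ unless $l,m\geq k$ or $l,m\leq-k$.

For $l,m\geq k$, the component of $u$ of type $(l,m)$ is a multiple of $\overline{\langle\pi(x)e_m,e_l\rangle}$. So it vanishes if $B_{lm}=0$. The same argument for $\bar u$ covers $l,m\leq-k$.

(2) Choose $r_0$ with $\cosh r_0=2A$. For $r\geq r_0$, we have $V_{lm}\geq0$ and $V_{lm}'\leq0$. By (\ref{ode}), the energy $I=|u_{lm}'|^2+(1+V_{lm})|u_{lm}|^2$ satisfies $I'\leq(1+\lambda)I$ there.

Since $u$ is smooth, $u_{lm}$ and $u_{lm}'$ decrease rapidly in $m$, uniformly on $[0,r_0]$. Therefore $|u_{lm}(r)|\leq C_pm^{-p}e^{(1+\lambda)r/2}$ for all $r$ and $p$. As the functions $u_{lm}$ are uniformly bounded,
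$$
|u_{lm}(r)|\leq C|u_{lm}(r)|^{1/(1+\lambda)}\leq C'_p\,m^{-p/(1+\lambda)}e^{r/2}.
$$
Only the component of type $(l,m)$ contributes to $B_{lm}$. The claim now follows from (\ref{coefficient}), because $k\geq2$.
\end{proof}

We also need to know that ${\mathcal E}_k$ is large. We use the Poincar\'e series of \cite{KK}; see \cite{Ka} for earlier results on their linear independence.

\begin{lemma}\label{poincare}
For all large $k$, the space ${\mathcal E}_k$ is infinite-dimensional.
\end{lemma}

\begin{proof}
For a polynomial $w$, put
$$
u_w(x)=\sum_{\gamma\in\Gamma}\big\langle e_k,\pi(\rho_0(\gamma)^{-1}x\rho(\gamma))w\big\rangle.
$$
The equivariant Lipschitz map gives $|\rho_0(\gamma)^{-1}x\rho(\gamma)|\geq(1-c)|\rho_0(\gamma)|-|x|-C$. By (\ref{coefficient}), the series converges absolutely and locally uniformly when $k(1-c)>1$. So $u_w$ is a continuous element of ${\mathcal E}_k$.

Let $d_\pi$ be the formal degree of $\pi$. By the Schur orthogonality relations, the form associated with $u_w$ satisfies
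$$
d_\pi B(e_k,w)=\sum_\gamma\langle\pi(\rho_0(\gamma))e_k,e_k\rangle\,\langle w,\pi(\rho(\gamma))w\rangle.
$$
The term $\gamma=1$ equals $\|w\|^2$. The sum of the others has modulus at most
$$
\|w\|^2\sum_{\gamma\neq1}\cosh^{-2k}(|\rho_0(\gamma)|/2),
$$
and the last sum is less than one for large $k$. Then $w\mapsto u_w$ is injective.
\end{proof}

\subsection{Boundary values}

Lemma~\ref{cone} says nothing about $B_{lm}$ when $l$ is fixed and $m\to\infty$. To reach this range we use the group.

\begin{proposition}\label{boundary}
Let $u\in{\mathcal E}_k\cap C^\infty(Y)$. Then
$$
s_u(z,\zeta)=\sum_{l,m\geq k}B_{lm}\,e_l(z)\,\overline{e_m(\zeta)}
$$
is smooth on $\D\times\overline\D$. The tensor $s_u\,dz^k\,d\bar\zeta^k$ is invariant under $(\rho_0,\rho)(\Gamma)$.
\end{proposition}

\begin{proof}
Let $K_z(z')=(1-\bar zz')^{-2k}$ be the reproducing kernel. For $z,\zeta\in\D$, we have $s_u(z,\zeta)=B(K_z,K_\zeta)$ and $\pi(g)K_z=\overline{g'(z)}^{\,k}K_{g(z)}$. So the invariance follows from (\ref{invariance}).

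Fix $r>1$. For $v$ bounded and holomorphic in $\{|z|<r\}$, let $|v|_r$ be its supremum norm. For smoothness it suffices to prove that, for all large $p$,
\begin{equation}\label{goal}
|B(v,w)|\leq C_{p,r}\,|v|_r\,\|w\|_{-p},\qquad w\in\HH^\infty.
\end{equation}
Indeed, (\ref{goal}) shows that the holomorphic functions $z\mapsto B(K_z,e_m)$ decrease rapidly in $m$, locally uniformly in $\D$.

Fix $\gamma\neq1$, and put $a=\rho_0(\gamma)$ and $b=\rho(\gamma)$. The translation length $\ell$ of $a$ exceeds that of $b$. So there is $\ell'<\ell$ with $|b^n|\leq n\ell'+C$ for $n\geq0$. For a form $T$, write $\gamma^*T(v,w)=T(\pi(a)v,\pi(b)w)$.

\medskip
{\em Step 1. Splitting the matrix.} Write $B=B'+B''$, where $B'$ keeps the entries with $l\leq m$. By (\ref{polynomial}), with $p_0=2k+2$ and any $p\geq0$,
\begin{equation}\label{halves}
|B'(v,w)|\leq C\|v\|_{-p}\|w\|_{p+p_0},\qquad
|B''(v,w)|\leq C\|v\|_{p+p_0}\|w\|_{-p}.
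\end{equation}

Let ${\mathcal C}'$ be the class of polynomially bounded matrices which decrease rapidly in every region $m\leq Al$. Define ${\mathcal C}''$ in the same way with the regions $l\leq Am$. By (\ref{diagonal}), up to a rapidly decreasing error, $(\gamma^*T)_{lm}$ is a polynomially bounded combination of entries $T_{l'm'}$ from a region of the same type, with $l'+m'$ comparable to $l+m$. So both classes are stable under $\gamma^*$.

By Lemma~\ref{cone}, $B'\in{\mathcal C}'$ and $B''\in{\mathcal C}''$. By (\ref{invariance}),
$$
Q:=\gamma^*B'-B'=B''-\gamma^*B''.
$$
Thus $Q$ lies in both classes, and so decreases rapidly. For every $p$,
\begin{equation}\label{Q}
|Q(v,w)|\leq C_p\|v\|_{-p}\|w\|_{-p}.
\end{equation}

\medskip
{\em Step 2. Vectors vanishing at a fixed point.} Suppose that $v$ vanishes to order $p$ at the repelling fixed point $\xi$ of $a$. A generator $X$ of the parabolic subgroup fixing $\xi$ satisfies ${\rm Ad}(a)X=e^{-\ell}X$. Up to a constant factor,
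$$
d\pi(X)=(z-\xi)^{2-2k}\,\partial_z\,(z-\xi)^{2k}.
$$
On functions vanishing at $\xi$, this operator has the right inverse
$$
v\mapsto(z-\xi)^{-2k}\int_\xi^z(z'-\xi)^{2k-2}v(z')\,dz'.
$$
This inverse is bounded for $|\cdot|_r$, and it lowers the order of vanishing by one. Hence $v=d\pi(X)^pv_0$ with $\|v_0\|\leq C|v|_r$. It follows that
\begin{equation}\label{decay}
\|\pi(a^n)v\|_{-p}=e^{-np\ell}\|d\pi(X)^p\pi(a^n)v_0\|_{-p}\leq Ce^{-np\ell}|v|_r.
\end{equation}

Now use the identity
$$
B'(v,w)=B'(\pi(a^n)v,\pi(b^n)w)-\sum_{i=0}^{n-1}Q(\pi(a^i)v,\pi(b^i)w).
$$
Take $p$ so large that $p\ell>(p+p_0)\ell'$. By (\ref{sobolev}), (\ref{halves}) and (\ref{decay}), the first term tends to zero as $n\to\infty$. By (\ref{sobolev}), (\ref{Q}) and (\ref{decay}), the $i$-th term of the sum has modulus at most
$$
Ce^{-ip(\ell-\ell')}|v|_r\|w\|_{-p}.
$$
Together with the bound (\ref{halves}) for $B''$, this proves (\ref{goal}) for such $v$.

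\medskip
{\em Step 3. General vectors.} Replacing $\gamma$ by $\gamma^{-1}$, we get (\ref{goal}) when $v$ vanishes to order $p$ at the other fixed point $\xi'$ of $a$. There are polynomials $P_1,P_2$ with
$$
(z-\xi)^pP_1+(z-\xi')^pP_2=1.
$$
Multiplying this identity by $v$ reduces the general case to the two cases above.
\end{proof}

\section{Analyticity and nonexistence results}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{analytic}]
By Propositions~\ref{positive} and \ref{surface}, $M$ lies in a complex surface $S$. The lines $T_q\F$ form a smooth CR section of ${\mathbb P}(TS)$ over $M$, because the slope $y_x$ is a CR function. By Corollary~\ref{extension}, this section extends to a holomorphic line field after we shrink $S$. This gives the holomorphic foliation.

It remains to show that $M$ is real analytic. We use a standard rescaling argument, in the charts of Section~\ref{derivatives} for $M\subset S$. For $q\in W_i$, consider the complex transversal
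$$
\tau_q(w)=(x(q),y(q)+\mu(q)w).
$$
Its derivative at $0$ is isometric for the metric on $N$. The sets $C_q=\tau_q^{-1}(M)$ are smooth curves through $0$, of uniformly bounded curvature.

Apply (\ref{max}) with $b=1$ and $s=1$. We get a point $q'$ in the plaque through $q$ such that $e^{\phi(q)-\phi(q')}\leq\theta$. This means that the holonomy $h$ from $\tau_q$ to $\tau_{q'}$ satisfies $|h'(0)|\leq\theta$. These holomorphic maps belong to a compact family. So there are $r>0$ and $\theta_2<1$ such that all of them are univalent on $\{|w|<r\}$, with $|h(w)|\leq\theta_2|w|$ there.

By iteration, we obtain univalent maps $h_n$ on this disc which fix $0$, tend to zero uniformly, and send $C_q$ into curves $C_{q_n}$. By the Koebe theorem, a subsequence of $g_n=h_n/h_n'(0)$ converges to a univalent map $g$.

For $w\in C_q$, the point $h_n(w)$ lies within $C|h_n(w)|^2$ of the tangent line to $C_{q_n}$ at $0$. So $g_n(w)$ lies within $C|h_n(w)|\,|g_n(w)|$ of a line through $0$ which depends only on $n$. Passing to a further subsequence, we see that $g$ maps $C_q$ into a line. Thus $C_q$ is real analytic. Near $q$, the hypersurface $M$ is the union of the plaques of the holomorphic foliation through this curve, so it is real analytic too.
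\end{proof}

The next observation is due to Brunella \cite{Bru}.

\begin{lemma}\label{concave}
Let $M\subset S$ be as in Theorem~\ref{analytic}. Let $d$ be the distance to $M$ for a Hermitian metric on $S$ which induces a positive metric on $N$. Then $-\log d$ is strictly plurisubharmonic on $\{0<d<\eps\}$ for small $\eps$.
\end{lemma}

\begin{proof}
Locally there are holomorphic coordinates $(z,\tau)$ with $M=\{{\rm Im}\,\tau=0\}$. Then $d=|{\rm Im}\,\tau|e^{-\psi}$, where $\psi$ is smooth and equals $\phi$ on $M$, for $t={\rm Re}\,\tau$. The Levi form of $-\log d$ is the sum of $|d\tau|^2/(4({\rm Im}\,\tau)^2)$ and the Levi form of $\psi$. It is positive near $M$, since $\psi_{z\bar z}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
The condition is clearly sufficient. Conversely, let $M\subset\CP^n$, and take a connected $S$ as in Theorem~\ref{analytic}. The tangent lines of the holomorphic foliation embed $S$ in the projective manifold ${\mathbb P}(T\CP^n)$.

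We use the theorem of Andreotti \cite{An}. If a connected locally closed complex submanifold of a projective space contains a relatively compact domain with strictly pseudoconcave boundary, then it lies in an algebraic variety of the same dimension. By Lemma~\ref{concave}, the sets $\{d<\eps\}$ are such domains for small $\eps$. So the image of $S$ lies in an irreducible algebraic surface.

Since $S$ is smooth, it lifts to an open subset of the smooth locus of the normalization of this surface. Resolving the singular points, we embed $S$ in a smooth projective surface $X$.

Let $x_1,x_2$ be two generic affine coordinates on $\CP^n$. The slope $f=dx_2/dx_1$ is a rational function on ${\mathbb P}(T\CP^n)$, and hence on $X$. The rational form $dx_2-f\,dx_1$ defines an algebraic foliation of $X$ which extends $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ads}]
Let $\Gamma$ act on $\D\times\CP^1$ by $(\rho_0,\rho)$. The quotient $X$ is a ruled surface. The Levi-flat hypersurface
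$$
M=\Gamma\backslash(\D\times\partial\D)
$$
divides it into two disc bundles, $\Omega_+=\{|\zeta|<1\}$ and $\Omega_-=\{|\zeta|>1\}$. A non-elementary group preserves no probability measure on the circle. So $M$ has no transverse invariant measure, and Sections 1 and 2 apply to it.

Let $u\in{\mathcal E}_k\cap C^\infty(Y)$. The reflection $\zeta\mapsto1/\bar\zeta$ commutes with $L$. By Proposition~\ref{boundary}, it turns $s_u\,dz^k\,d\bar\zeta^k$ into a holomorphic section $\omega_u$ of $K_X^k$ over $\Omega_-$, smooth up to the boundary. Here $K_X$ is the canonical bundle. The boundary value of $\omega_u$ is a smooth CR section over $M$, and it determines the form $B$.

\medskip
(1) By Lemma~\ref{cone}(1), the real linear map $u\mapsto(\omega_u|_M,\omega_{\bar u}|_M)$ is injective. By Proposition~\ref{finite}, its target is finite-dimensional. Hence ${\mathcal E}_k\cap C^\infty(Y)$ is finite-dimensional. By Lemma~\ref{poincare}, it is not dense for large $k$.

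\medskip
(2) We extend $\omega_u$ to the whole ruled surface, following the strategy of \cite{Ad}. By Corollary~\ref{extension}, $\omega_u|_M$ extends holomorphically to a neighborhood of $M$. By boundary uniqueness, the extension agrees with $\omega_u$ on the side of $\Omega_-$. So $\omega_u$ is holomorphic outside a compact subset of $\Omega_+$.

By Lemma~\ref{concave}, $\Omega_+$ has an exhaustion function which is strictly plurisubharmonic outside a compact set. By Grauert's theorems \cite{Gr}, such a surface is either Stein or contains a compact curve of negative self-intersection. But $H_2(\Omega_+,{\mathbb Z})$ is generated by a smooth section of the disc bundle. Its self-intersection is the Euler number of $\rho$, which is zero. Thus $\Omega_+$ is Stein.

On a Stein surface, the first cohomology with compact supports of any holomorphic line bundle vanishes. So the Hartogs extension theorem holds, and $\omega_u$ extends to $X$. Since $K_X$ has degree $-2$ on the fibres, $\omega_u=0$. The same holds for $\bar u$, and $u=0$ by Lemma~\ref{cone}(1).
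\end{proof}

\subsection{Geometric examples}\label{examples}

1. Let $M\subset\CP^2$ be a closed smooth Levi-flat hypersurface. The complexified normal bundle of $\F$ is a quotient of the Griffiths positive bundle $T\CP^2$, so the Fubini--Study metric induces a positive metric on $N$. By Proposition~\ref{positive} and Theorem~\ref{analytic}, $M$ is real analytic.

For a real analytic Levi-flat hypersurface without transverse invariant measure in a projective surface, the foliation extends to an algebraic foliation of the surface (\cite{Can}; see \cite{LN} for $\CP^2$). Thus $M$ is a compact invariant set of an algebraic foliation of $\CP^2$ which avoids the singular points. It therefore contains an exceptional minimal set. In the same way, the theorem of \cite{Can} holds for smooth hypersurfaces in every projective surface.

\medskip
2. Let a closed surface group act on the circle through a free group on three generators. Let two generators act as a Schottky group, and let the third act by a diffeomorphism whose support is a small arc. The suspension has no transverse invariant measure. It also has a nontrivial holonomy germ which is the identity on one side, and such a germ is not analytic in any coordinate.

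Give the leaves the complex structure of the base. By Theorem~\ref{analytic}, the suspension has no smooth CR embedding in any complex manifold. By \cite{OS}, it has projective CR embeddings of every finite class $C^r$.

\medskip
3. Let $\rho$ factor through a free group on two generators. Send them to hyperbolic elements close to the identity, with no common fixed point. Then $\rho$ is non-elementary, has Euler number zero, and satisfies the Lipschitz condition. The manifolds $Y$ obtained in this way are arbitrarily small deformations of $\rho_0(\Gamma)\backslash L$.

On $\rho_0(\Gamma)\backslash L$, analytic functions are dense in each eigenspace \cite{KKbook}. The eigenvalues $k(k-1)$ with large $k$ persist under the deformation \cite{KK}. By Theorem~\ref{ads}, none of the corresponding nonzero eigenfunctions on $Y$ is smooth.

\subsection{Concluding remarks}

1. The assumption on invariant measures cannot be omitted from Theorem~\ref{analytic}. The product of a closed Riemann surface with a smooth non-analytic Jordan curve in $\CP^1$ is a counterexample.

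\medskip
2. We do not decide whether $\CP^2$ contains a closed Levi-flat hypersurface. We show that the smooth and the real analytic versions of this question are equivalent.

\medskip
3. Theorem~\ref{ads} concerns the eigenvalues $k(k-1)$, which suffice to answer the question of \cite{KKbook}. For other eigenvalues, the matrix $B$ also has entries with $lm<0$, and the proof of Lemma~\ref{cone} does not control them.

\end{document}
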